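\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\title{Averaging in weighted spaces and the dimension of inertial manifolds for the Navier--Stokes equations on the 2-sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newcommand{\Remark}{\medskip\noindent{\em Remark}. }
\newcommand{\R}{\mathbf{R}}
\newcommand{\Op}{\mathrm{Op}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\av}[1]{\langle #1\rangle}
\renewcommand{\Re}{\mathrm{Re}\,}

\begin{document}
\maketitle

\begin{abstract}
We consider the Navier--Stokes equations on the unit 2-sphere, with ordinary viscosity and a steady analytic force of Grashof number $\Gamma$. We show that they have an inertial manifold of dimension $\mathcal{O}(\Gamma^4\log^4\Gamma)$. More precisely, for every $N\geq C\Gamma^2\log^2\Gamma$, the gap in the spectrum of the Laplacian below degree $N$ gives rise to an inertial manifold of dimension $N^2-1$. This range of $N$ is optimal up to the logarithm. The proof averages the transport term along the geodesic flow, in exponentially weighted spaces on the FBI transform side.
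\end{abstract}

\section{Introduction}

An inertial manifold of a dissipative evolution equation is a finite-dimensional, positively invariant Lipschitz manifold which attracts every solution exponentially. The notion is due to Foias, Sell and Temam~\cite{FST}. On such a manifold the equation becomes a system of ordinary differential equations. For the two-dimensional Navier--Stokes equations one asks whether this reduction exists, and how many equations it requires. This paper is about the second question. The global attractor on the sphere has dimension bounded by a power of the Grashof number~\cite{Il}, and the problem is to obtain a power bound for an inertial manifold as well.

We work on the unit sphere $S^2\subset\R^3$ and write the equations in terms of the vorticity,
\begin{equation}\label{NS}
\partial_t\omega+u\cdot\nabla(\omega+\ell)=\nu\Delta\omega+g,\qquad u=u[\omega]:=x\times\nabla\Delta^{-1}\omega .
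\end{equation}
Here $\nu>0$ is the viscosity, $g$ is the curl of a time independent force, and $\ell=\kappa x_3$ is the Coriolis parameter, which may vanish. The phase space $H$ consists of the real functions in $L^2(S^2)$ of mean zero, and $\|\cdot\|$ is the $L^2$-norm. It is classical that (\ref{NS}) is globally well posed in $H$, that the solutions are smooth for $t>0$ when $g$ is smooth, and that there is a compact global attractor; see~\cite{Il},~\cite{CRT}.

By a rotation field we mean a vector field $Z=(n\times x)\cdot\nabla$ with $|n|=1$. Our only assumption is that, for some $\Gamma\geq2$,
\begin{equation}\label{Gr}
\|Z^jg\|_\infty\leq\nu^2\,j!\,\Gamma^{j+1}\quad\text{for all $j\geq0$ and all rotation fields $Z$},\qquad|\kappa|\leq\nu\Gamma .
\end{equation}
We call $\Gamma$ the Grashof number. For a fixed analytic $g\neq0$ and a fixed $\kappa$, we may take $\Gamma=\nu^{-2}\|g\|_\infty$ as soon as $\nu$ is small. By Bernstein's inequality, the first condition in (\ref{Gr}) also holds for every sum of spherical harmonics of degree at most $\Gamma$ with $\|g\|_\infty\leq\nu^2\Gamma$.

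The eigenvalues $k(k+1)$ of $-\Delta$ have gaps of size $2k$, and the transport term is of size $k\|u\|_\infty$ at degree $k$. The spectral gap condition of~\cite{FST} therefore holds only for small forces; see the survey~\cite{Ze}. Kwak~\cite{Kw} proposed to avoid this condition by embedding the equations in a larger system. Temam and Wang~\cite{TW} applied his method on the sphere and stated a bound for the dimension in terms of Grashof numbers. The method contains an error, which is explained by Kostianko and Zelik in~\cite{KZ2}. Manifolds associated with a periodic solution are studied in~\cite{VN}. The existence problem on the sphere is treated in the recent preprint~\cite{Pr}, and we claim no novelty for existence as such. We have not tracked the constants in that work. To our knowledge, no bound on the dimension by a power of the Grashof number has been proved for the Navier--Stokes equations with ordinary viscosity.

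Our purpose is to prove such a bound. In Theorem~\ref{main} we obtain an inertial manifold of dimension $N^2-1$ for every integer
\begin{equation}\label{N}
N\geq C_0\,\Gamma^2\log^2\Gamma ,
\end{equation}
where $C_0$ is an absolute constant. In Theorem~\ref{sharp} we show that the same statement is false for large $N\leq(\Gamma/48)^2$.

The main idea comes from the work of Hitrik and Sj\"ostrand~\cite{HS} on semiclassical operators with symbol $p+i\epsilon q$, where the $H_p$-flow is periodic and $q$ has vanishing flow average. Extending the averaging method of Weinstein~\cite{We}, they solve $H_pG=q$ and use $\epsilon G/h$ as an exponential weight on the FBI transform side. This reduces the perturbation to $\mathcal{O}(\epsilon^2)$, so the spectral gaps survive as long as $\epsilon\ll h^{1/2}$, although the weight is then very large. For us $h=1/N$, and $\epsilon$ is of order $\Gamma h$. We apply their idea to the part of the transport term which has vanishing average. The average itself is skew-adjoint and commutes with $\Delta$, so it does no harm. The condition $\epsilon\ll h^{1/2}$ becomes $N\gg\Gamma^2$.

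On the circle, Kostianko and Zelik~\cite{KZ1} reduced a drift to its mean by a multiplier which depends on the low modes of the solution, and we borrow that device. The difficulty with the dimension is that the conjugating operator has a condition number which is exponentially large in $\Gamma$. No error term of polynomial size may be multiplied by this number. All such terms will therefore be estimated directly in the weighted norm.

The sections are arranged in the following way.

\noindent In section 2 we find an absorbing set of analytic functions, with explicit bounds.

\noindent In section 3 we introduce an FBI transform which intertwines the degree operator with the geodesic flow exactly, and we prove weighted estimates for it.

\noindent In section 4 we carry out the averaging for the linear drift--diffusion operator.

\noindent In section 5 we turn this into a change of variables for (\ref{NS}).

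\noindent In section 6 we construct the manifold and state the main result.

\noindent In section 7 we show, using a zonal flow, that the power of $\Gamma$ in (\ref{N}) cannot be lowered.

\section{Analytic bounds and the absorbing set}

Replacing $\omega(t)$ by $\nu^{-1}\omega(t/\nu)$, we may assume that $\nu=1$. Let $\Pi_k$ be the projection onto the spherical harmonics of degree $k$, and put
\[
K=\sum k\Pi_k,\quad A=-\Delta=K(K+1),\quad\Lambda=K+\tfrac12,\quad P_n=\sum_{k<n}\Pi_k,\quad Q_n=1-P_n,
\]
for real $n$. We write $\|w\|_s=\|\Lambda^sw\|$ for the norm in the Sobolev space $H^s$. Functions are complex valued when we discuss linear operators, and real with mean zero when we discuss (\ref{NS}). The letters $C$ and $c$ denote positive absolute constants. We write (\ref{NS}) as
\[
\partial_t\omega=\cV(\omega):=g-A\omega-u[\omega]\cdot\nabla(\omega+\ell).
\]

If $Z_1,Z_2,Z_3$ are the rotation fields of the coordinate axes, then $x\times\nabla f=(Z_1f,Z_2f,Z_3f)$. If $f$ and $w$ are polynomials of degrees $k$ and $l$, then $(x\times\nabla f)\cdot\nabla w=\det(x,\nabla f,\nabla w)$ has degree less than $k+l$. The antisymmetry of the determinant gives
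\begin{equation}\label{swap}
u[w]\cdot\nabla f=(x\times\nabla f)\cdot\nabla A^{-1}w .
\end{equation}
Since $u[\cdot]$ is divergence free and $H^{1/2}\subset L^4$, we also have
\begin{equation}\label{bil}
\|u[f]\|_\infty\leq C\|f\|_{1/2},\qquad\|u[f]\cdot\nabla w\|_{-1}+\|u[w]\cdot\nabla f\|_{-1}\leq C\|f\|_{1/2}\|w\| .
\end{equation}
By (\ref{bil}) and Duhamel's formula, a solution with initial value in $H^{1/2}$ is continuous with values in that space.

The function $\widetilde\omega=\omega+\ell$ satisfies $(\partial_t+A+u\cdot\nabla)\widetilde\omega=g+2\ell$. The propagator of the operator on the left is a contraction in $L^\infty$, and it decays like $e^{-2t}$ in $H$. By Nash's estimate~\cite{Na}, it maps $L^2$ to $L^\infty$ in unit time, with a bound that does not depend on the divergence free drift. Its norm on bounded functions of mean zero is therefore at most $Ce^{-2t}$. Hence $\|\widetilde\omega(t)\|_\infty\leq C\Gamma$ after a time that depends only on $\|\omega(0)\|$.

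We pass to analytic bounds by an argument in the spirit of~\cite{GK}. Fix a rotation field $Z$ and an integer $n$, and put $|f|_\tau=\sum_{j\leq n}\tau^j\|Z^jf\|_\infty/j!$. For $0<t\leq1$, the operators $Ze^{-tA}$ and $e^{-tA}\,\mathrm{div}$ have norm at most $Ct^{-1/2}$ in $L^\infty$. As $Z$ commutes with $A$, the norm of $Z^je^{-tA}$ is at most $(Cj/t)^{j/2}$. The binomial formula then gives
\[
|e^{-tA}f|_{\sigma+\tau}\leq C|f|_\sigma\quad\text{if }\tau^2\leq2t .
\]
The bilinear map $(f,w)\mapsto u[f]\cdot\nabla w=\mathrm{div}(w\,u[f])$ commutes with rotations, and $\|u[f]\|_\infty\leq C\|f\|_\infty$. By Leibniz' rule,
\[
|e^{-tA}(u[f]\cdot\nabla w)|_\sigma\leq Ct^{-1/2}|f|_\sigma|w|_\sigma .
\]
Take as the origin any time at which $\|\widetilde\omega\|_\infty\leq C\Gamma$, and let $y(t)=|\widetilde\omega(t)|_{\sqrt t}$. In Duhamel's formula we split $e^{-(t-s)A}$ into two equal factors and use $\sqrt t\leq\sqrt s+\sqrt{t-s}$. Since $|g|_\tau+|\ell|_\tau\leq C\Gamma$ for $\tau\leq1/(2\Gamma)$, we get
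\[
y(t)\leq C\Gamma+C\int_0^t(t-s)^{-1/2}\,y(s)\,(y(s)+\Gamma)\,ds,\qquad 0\leq t\leq(2\Gamma)^{-2}.
\]
The function $y$ is continuous, so $y(t)\leq C\Gamma$ for $t\leq c\Gamma^{-2}$, uniformly in $n$ and $Z$. Thus there is a number $R=C\Gamma\geq\Gamma$ such that every solution lies in
\begin{equation}\label{C}
\cC=\{\omega\in H;\ \|Z^j\omega\|_\infty\leq j!\,R^{j+1}\text{ for all $j$ and $Z$}\}
\end{equation}
after a time that depends only on $\|\omega(0)\|$. In particular, $\cC$ contains the attractor. It also contains $g$.

By Schur's lemma, the mean of $\|Z^j\Pi_k\omega\|^2$ over all axes equals $(2k+1)^{-1}\sum_{|m|\leq k}m^{2j}\|\Pi_k\omega\|^2$. For $\omega\in\cC$ this gives $k^j\|\Pi_k\omega\|\leq C\sqrt k\,j!R^{j+1}$. We multiply by $(2R)^{-j}/j!$ and sum, and find
\begin{equation}\label{decay}
\|\Pi_k\omega\|\leq CR\sqrt k\,e^{-k/(2R)},\qquad\omega\in\cC .
\end{equation}
So $\cC$ is compact in every Sobolev space.

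We now introduce the parameters of the proof. Let $0<\eta\leq1/4$ be a small absolute constant, to be fixed in section 6. The constants $C$, $c$ will not depend on $\eta$. Let $N$ satisfy (\ref{N}), where $C_0$ is large depending on $\eta$, and put
\[
L=\eta\sqrt N,\qquad M=N/16,\qquad E=e^{\sqrt N}.
\]
Since $\sqrt N/R\geq c\sqrt{C_0}\log\Gamma$, it follows from (\ref{decay}) that
\begin{equation}\label{tails}
\sum_{k\geq\sqrt N}k^3e^{k/\sqrt N}\|\Pi_k\omega\|\leq1,\qquad\|Q_{M/2}\,\omega\|_3<E^{-3},\qquad\omega\in\cC .
\end{equation}
Indeed, the left hand sides are at most $CR^6e^{-\sqrt N/(8R)}$ and $CR^6e^{-M/(8R)}$, respectively.

A rotation about a real axis through an angle $i\tau$, where $\tau$ is real and $|\tau|\leq N^{-1/2}$, will be called admissible. For a polynomial $f$ on $S^2$, scalar or vector valued, put
\[
[f]=\sup\{|f(\cR y)|;\ y\in S^2,\ \cR\text{ admissible}\},\qquad[f]_1=[f]+\sum_{i=1}^3[Z_if],
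\]
with $Z_i$ acting on each component. If $f$ has degree at most $k$, then $f(\cR y)$ is a trigonometric polynomial of degree at most $k$ in the angle, so that $[f]\leq e^{k/\sqrt N}\|f\|_\infty$. We introduce the compact convex set
\[
\cK=\{a\in P_MH;\ [u[a]]_1\leq L\}.
\]
Let $\cB$ be the set of all $\omega\in H^{1/2}$ such that, with $a=P_M\omega$,
\begin{equation}\label{B}
\begin{aligned}
&[u[a]]_1<L, && [x\times\nabla(a+\ell)]<\eta N,\\
&\|u[P_M\cV(\omega)]\|_\infty<\eta N,\qquad && \|Q_M\omega\|_{1/2}<E^{-3}.
\end{aligned}
\end{equation}
This set is open in $H^{1/2}$, and $\|\omega\|_{1/2}\leq CN$ on it.

Let us check that $\cC\subset\cB$. We use the logarithmic inequality for a pseudodifferential operator $B$ of order zero (\cite{Ta}, Appendix B), in the form
\[
\|Bf\|_\infty\leq C_B\bigl(\|f\|_\infty\log\Gamma+\Gamma^{-1}\|f\|_{C^1}\bigr).
\]
For $\omega\in\cC$ we have $\|\omega\|_\infty+\|u[\omega]\|_\infty\leq C\Gamma$ and $\|\nabla\omega\|_\infty\leq C\Gamma^2$. We apply the inequality first to $f=\omega$ and then to $f=(\omega+\ell)u[\omega]$, and get
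\[
\|u[\omega]\|_{C^1}\leq C\Gamma\log\Gamma,\qquad\|u[\cV(\omega)]\|_\infty\leq C\Gamma^2\log\Gamma .
\]
Let $f$ be one of $u[\omega]$, $Z_iu[\omega]$, $x\times\nabla(\omega+\ell)$. Splitting $P_Mf$ at degree $\sqrt N$ and using the first bound in (\ref{tails}), we find $[P_Mf]\leq C\|f\|_\infty+C$. By (\ref{N}), this gives the first two conditions in (\ref{B}). The fourth is contained in (\ref{tails}). For the third, notice that $Q_M\cV(P_{M/2}\omega)=Q_Mg$. The second bound in (\ref{tails}), for $\omega$ and for $g$, then gives $\|Q_M\cV(\omega)\|_1\leq N^CE^{-3}\leq1$. Hence $\|u[P_M\cV(\omega)]\|_\infty\leq C\Gamma^2\log\Gamma<\eta N$.

We have proved the following.

\begin{prop}\label{absorb}
The set $\cC$ is a compact subset of the bounded open set $\cB\subset H^{1/2}$. Every solution of {\rm(\ref{NS})} lies in $\cC$ for $t\geq t_0$, where $t_0$ depends only on a bound for $\|\omega(0)\|$.
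\end{prop}

\section{The FBI transform and weighted estimates}

The use of exponential weights on the FBI transform side goes back to~\cite{Sj}. Transforms on the sphere with the kernel below were studied in~\cite{Ii}. We shall derive all that is needed.

Points of phase space will be written $\alpha=(r,x,\xi)$, where $r>0$ and $x,\xi$ are orthogonal unit vectors in $\R^3$. Put
\[
\zeta=x+i\xi,\qquad J=r\,x\times\xi,\qquad e_\alpha(y)=e^{r(\zeta\cdot y-1)},\quad y\in S^2 .
\]
Since $\zeta\cdot\zeta=0$, the function $(\zeta\cdot y)^k$ is a spherical harmonic of degree $k$. Therefore
\begin{equation}\label{exp}
\Pi_ke_\alpha=e^{-r}\frac{(r\,\zeta\cdot y)^k}{k!},\qquad Ke_\alpha=\bigl(r+r\,\zeta\cdot(y-x)\bigr)e_\alpha .
\end{equation}
The geodesic flow $\phi_s$ fixes $r$ and sends $\zeta$ to $e^{-is}\zeta$, so that $e_{\phi_s\alpha}=e^{-isK}e_\alpha$.

Let $\cT w(\alpha)=(w,e_\alpha)$, and let $dm$ be the rotation invariant probability measure on the pairs $(x,\xi)$. It is also invariant under $\phi_s$. We have $\|(\zeta\cdot y)^k\|^2=4\pi\,4^k(k!)^2/(2k+1)!$, so Schur's orthogonality relations give
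\[
\int|\cT w|^2\,dm=4\pi e^{-2r}\sum_k\frac{(2r)^{2k}}{(2k+1)(2k+1)!}\,\|\Pi_kw\|^2 .
\]
Introduce the signed measure $d\mu=\pi^{-1}r(2r-1)\,dr\,dm$, and put
\[
\cT^\dagger F=\int F(\alpha)\,e_\alpha\,d\mu(\alpha),\qquad\Op(f)=\cT^\dagger f\,\cT ,
\]
where the integral is taken in the weak sense. If $f$ depends on $r$ only, then $\Op(f)$ acts at degree $k$ as multiplication by
\begin{equation}\label{radial}
\int_0^\infty f(t/2)\,p_k(t)\,dt,\qquad p_k(t)=\frac{t^{2k+1}(t-1)e^{-t}}{(2k+1)(2k+1)!}.
\end{equation}
Here $\int p_k=1$ and $\int|p_k|\leq3$. Norms of functions on phase space will be taken in $L^2(|\mu|)$. We conclude that
\[
\cT^\dagger\cT=1,\qquad\|\cT\|\leq\sqrt3,\qquad\|\cT^\dagger\|\leq\sqrt3 .
\]
The adjoint of $\Op(f)$ is $\Op(\bar f)$. The operator $\Op(f)$ preserves real functions if $\bar f(r,x,-\xi)=f(r,x,\xi)$. Finally, $e^{isK}\Op(f)e^{-isK}=\Op(f\circ\phi_s)$, and hence
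\begin{equation}\label{egorov}
[K,\Op(f)]=-i\,\Op(\partial_sf),
\end{equation}
where $\partial_s$ is the derivative along the flow.

The weights will be supported in the region $\Omega=\{N/2\leq r\leq2N\}$, on which $\mu$ is positive. Distances are measured by
\[
d(\alpha,\alpha')=\sqrt N\,|x-x'|+|J-J'|/\sqrt N .
\]
For a continuous family $b=(b_\alpha)_{\alpha\in\Omega}$ of polynomials in $y$, let $\|b\|$ be the least number such that
\[
|b_\alpha(\cR y)|\leq\|b\|\,(1+\sqrt N|y-x|)
\]
for all $\alpha\in\Omega$, $y\in S^2$ and admissible $\cR$. We claim that
\begin{equation}\label{kernel}
|(b_\alpha e_\alpha,e_{\alpha'})|\leq C\|b\|\,N^{-1}e^{-d(\alpha,\alpha')/32}\quad\text{for $\alpha\in\Omega$ and all $\alpha'$}.
\end{equation}

The scalar product is the integral over $S^2$ of the entire function $b_\alpha(y)\exp((r\zeta+r'\bar\zeta')\cdot y-r-r')$. It does not change if $y$ is rotated about an axis $n$ through a real angle. By analytic continuation, the same holds for the angle $i\tau$, $\tau=N^{-1/2}$. This replaces $y$ by
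\[
\cR y=y+(\cosh\tau-1)y_\perp+i\sinh\tau\;n\times y,
\]
where $y_\perp$ is the component of $y$ orthogonal to $n$. We have $x\cdot y-1=-|y-x|^2/2$ and $\xi\cdot(n\times y)=n\cdot(y\times\xi)$. Hence
\begin{align*}
\Re(\zeta\cdot\cR y)-1&\leq-\tfrac12|y-x|^2+\tau^2+2\tau|y-x|-\sinh\tau\;n\cdot(x\times\xi)\\
&\leq-\tfrac14|y-x|^2+5\tau^2-\sinh\tau\;n\cdot(x\times\xi).
\end{align*}
The same bound holds for $\bar\zeta'$, with $(x',-\xi')$ in place of $(x,\xi)$. We take $n$ in the direction of $J-J'$, and use $r+r'\leq4N+|J-J'|$. For $N\geq100$, the real part of the exponent is then at most
\[
20-\frac r4|y-x|^2-\frac{r'}4|y-x'|^2-\frac{|J-J'|}{2\sqrt N}.
\]
If $r'\geq N/4$, then $\frac r8|y-x|^2+\frac{r'}4|y-x'|^2\geq N|x-x'|^2/32$. If $r'<N/4$, then $|J-J'|\geq N/4\geq N|x-x'|/8$. In both cases the real part is at most $C-N|y-x|^2/16-d/32$. Integration in $y$ gives (\ref{kernel}).

Next, the kernel
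\begin{equation}\label{schur}
N^{-1}e^{-d(\alpha,\alpha')/64}\,1_{\{\alpha\in\Omega\text{ or }\alpha'\in\Omega\}}
\end{equation}
defines an operator of norm at most $C$ on $L^2(|\mu|)$. Indeed, $d|\mu|(\alpha')\leq C(1+r')\,dx'\,dJ'$, where $dJ'$ is the Lebesgue measure on the plane orthogonal to $x'$. On the support of (\ref{schur}) we have $1+r'\leq CN(1+d)$. Since $\int(1+d)e^{-d/64}\,dx'\,dJ'\leq C$ and the kernel is symmetric, Schur's test applies.

Let now $G$ be a real function on phase space such that
\begin{equation}\label{weight}
G=0\text{ outside }\Omega,\qquad|G(\alpha)-G(\alpha')|\leq\eta_1\,d(\alpha,\alpha'),
\end{equation}
with $\eta_1\leq1/128$, and put $\|w\|_G=\|e^G\cT w\|$. We have
\[
(w,b_\alpha e_\alpha)=\int\cT w(\alpha')\,(e_{\alpha'},b_\alpha e_\alpha)\,d\mu(\alpha').
\]
By (\ref{kernel}), (\ref{schur}) and (\ref{weight}), this gives the first of the two estimates
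\begin{equation}\label{mol}
\|1_\Omega\,e^{G(\alpha)}(w,b_\alpha e_\alpha)\|\leq C\|b\|\,\|w\|_G,\qquad\Bigl\|\int_\Omega F(\alpha)\,b_\alpha e_\alpha\,d\mu\Bigr\|\leq C\|b\|\,\|F\| .
\end{equation}
The second is the dual of the first for $G=0$.

The projection $\Pi=\cT\cT^\dagger$ has the kernel $(e_{\alpha'},e_\alpha)$ with respect to $\mu$. Consider
\[
F=e^G\cT w-\cT\Op(e^G)w=[e^G,\Pi]\,\cT w .
\]
The kernel of $[e^G,\Pi]e^{-G}$ vanishes unless $\alpha$ or $\alpha'$ lies in $\Omega$. By (\ref{kernel}) with $b=1$, it is bounded by $C\eta_1$ times (\ref{schur}). Thus $\|F\|\leq C\eta_1\|w\|_G$. If $\eta_1$ is small, it follows that $\|w\|_G$ and $\|\Op(e^G)w\|$ are comparable. Notice also that $\Pi F=0$. Therefore
\[
\Op(fe^G)w-\Op(f)\Op(e^G)w=\cT^\dagger(fF)=\cT^\dagger[\Pi,f]F .
\]
If $f$ vanishes outside $\Omega$ and has Lipschitz constant $\lambda$ with respect to $d$, then the kernel of $[\Pi,f]$ is bounded by $C\lambda$ times (\ref{schur}).

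These estimates give the first two parts of the next proposition. The third part follows by applying (\ref{mol}) under the integral that defines $\Op(f)$.

\begin{prop}\label{calc}
Let $G$ satisfy {\rm(\ref{weight})}, with $\eta_1$ less than a suitable absolute constant, and let $w$ be smooth.
\begin{enumerate}
\item[\rm(i)] We have $C^{-1}\|w\|_G\leq\|\Op(e^G)w\|\leq C\|w\|_G$.
\item[\rm(ii)] If $f$ vanishes outside $\Omega$ and has Lipschitz constant $\lambda$ with respect to $d$, then
\[
\|\Op(fe^G)w-\Op(f)\Op(e^G)w\|\leq C\lambda\|w\|_G .
\]
\item[\rm(iii)] Let $Y$ be $K$ or a smooth vector field, and suppose that $Ye_\alpha=(p(\alpha)+b_\alpha)e_\alpha$ for $\alpha\in\Omega$, where $p$ is a bounded scalar function. If $|f|\leq1_\Omega\,e^G$, then
\[
\|Y\Op(f)w-\Op(pf)w\|+\|\Op(f)Y^*w-\Op(\bar pf)w\|\leq C\|b\|\,\|w\|_G .
\]
\end{enumerate}
\end{prop}

\Remark We shall also need some crude bounds. For $\alpha\in\Omega$, (\ref{exp}) gives $|\Pi_ke_\alpha|\leq e^{-r}r^k/k!$. Inserting the factors $2^{N/4-k}$ and $2^{k-4N}$ into the two tails of the Poisson series, we get
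\[
|\Lambda^2e_\alpha|\leq CN^2,\qquad|\Lambda^2P_{4M}e_\alpha|\leq N^2(2/e)^{N/4},\qquad|Q_{4N}e_\alpha|\leq(e^2/16)^N .
\]
Moreover $\mu(\Omega)\leq CN^3$. Hence, if $|f|\leq1_\Omega$,
\begin{equation}\label{crude}
\begin{gathered}
\|\Op(f)\|_{H^{-2}\to H^2}\leq CN^7,\qquad\|\Op(f)Q_{4N}\|\leq Ce^{-cN},\\
\|P_{4M}\Op(f)\|_{H^{-2}\to H^2}+\|\Op(f)P_{4M}\|_{H^{-2}\to H^2}\leq Ce^{-cN}.
\end{gathered}
\end{equation}

\section{Averaging reduction of the transport term}

Let $a\in\cK$, $u=u[a]$ and $X=X_a=u\cdot\nabla$. The operator $X$ is skew-adjoint, and it raises the degree by less than $M$. Put $q(x,\xi)=u(x)\cdot\xi$. Since $u(x)\cdot x=0$,
\begin{equation}\label{Xe}
Xe_\alpha=(irq+b_\alpha)e_\alpha,\qquad b_\alpha(y)=r\,(u(y)-u(x))\cdot\zeta .
\end{equation}
The bound $[u]_1\leq L$ gives $|u(\cR y)-u(x)|\leq CL(N^{-1/2}+|y-x|)$ for admissible $\cR$. Thus $\|b\|\leq CL\sqrt N=C\eta N$. Similarly, by (\ref{exp}), Proposition~\ref{calc}(iii) applies to $Y=K$ with $p=r$ and $\|b\|\leq C\sqrt N$.

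As in~\cite{HS}, we introduce the flow average and a solution of the transport equation,
\[
\av q=\frac1{2\pi}\int_0^{2\pi}q\circ\phi_s\,ds,\qquad G_0=-\frac1{4\pi}\int_0^{2\pi}(s-\pi)\,q\circ\phi_s\,ds .
\]
Then $2\partial_sG_0=\av q-q$ and $|G_0|\leq\|u\|_\infty$. The functions $q$ and $\av q$ are odd in $\xi$, and $G_0$ is even. All three have Lipschitz constant at most $CL$ in $(x,\xi)$. Fix $\chi_0\in C_0^\infty((1/2,2);[0,1])$ equal to $1$ on $[3/4,3/2]$, and put
\[
\chi=\chi_0(r/N),\qquad G=\chi\,(L+G_0),\qquad\sigma=2ir\,\partial_sG=i\chi r(\av q-q).
\]
The constant $L$ has been added in order to have $0\leq G\leq2L$. On $\Omega$, the vector $\xi=J\times x/|J|$ satisfies $|\xi-\xi'|\leq Cd/\sqrt N$. It follows that (\ref{weight}) holds with $\eta_1=C\eta$, and that $\sigma$ has Lipschitz constant at most $C\eta N$. We take $\eta$ so small that Proposition~\ref{calc} applies, and define
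\[
T_0=\Op(e^G)=1+\Op(e^G-1),\qquad S_0=X+\Op(\sigma).
\]
Both operators preserve real functions. The operator $T_0$ is selfadjoint with $T_0\geq1$, and $S_0$ is skew-adjoint.

We now compute the commutator of $T_0$ with $A+X$. Since $0\leq e^G-1\leq1_\Omega e^G$, Proposition~\ref{calc}(iii) shows that $X\Op(e^G-1)w$ and $\Op(e^G-1)Xw$ both differ from $\Op(irq(e^G-1))w$ by at most $C\eta N\|w\|_G$. Thus
\[
\|[T_0,X]w\|\leq C\eta N\|w\|_G .
\]
By (\ref{egorov}), with $f=e^G\partial_sG$,
\[
[T_0,A]=i\bigl(K\Op(f)+\Op(f)K+\Op(f)\bigr).
\]
Here $|f|\leq L\,1_\Omega e^G$, so Proposition~\ref{calc}(iii) for $K$ gives
\begin{equation}\label{TA}
\|[T_0,A]w-\Op(\sigma e^G)w\|\leq CL\sqrt N\|w\|_G .
\end{equation}
By Proposition~\ref{calc}(ii), we may replace $\Op(\sigma e^G)$ by $\Op(\sigma)T_0$ in this estimate. With part (i) of the same proposition, we obtain
\begin{equation}\label{nf0}
\|T_0(A+X)w-(A+S_0)T_0w\|\leq C\eta N\|T_0w\| .
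\end{equation}

Next we show that $S_0$ nearly commutes with $P_N$. By (\ref{Xe}) and Proposition~\ref{calc}(iii) with the zero weight,
\[
S_0=X(1-\Op(\chi))+\Op(i\chi r\av q)+\mathcal{O}(\eta N)
\]
in the operator norm of $L^2$. The second term commutes with $K$, by (\ref{egorov}). Only the degrees $N-M\leq k<N$ contribute to $Q_NX(1-\Op(\chi))P_N$. For these $k$ we have $\chi_0(t/(2N))=1$ when $|t-2k|\leq N/4$. Since $\int(t-2k)^2|p_k(t)|\,dt\leq Ck$, it follows from (\ref{radial}) that $1-\Op(\chi)=\mathcal{O}(1/N)$ at these degrees, while $X$ has norm at most $CNL$ there. Hence $\|Q_NS_0P_N\|\leq C\eta N$. The same bound holds for $P_NS_0Q_N$, by skew-adjointness.

We may therefore pass to the operators
\[
S=(P_N-\Pi_0)S_0(P_N-\Pi_0)+Q_NS_0Q_N,\qquad T=1+Q_{2M}(T_0-1)Q_{2M},
\]
which preserve the functions of mean zero. We have $\Pi_0X=X\Pi_0=0$ and $e^G\leq E^{1/2}$. So (\ref{crude}) gives
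\[
\|S-S_0\|\leq C\eta N,\qquad\|T-T_0\|_{H^{-2}\to H^2}\leq Ce^{-cN}.
\]
As $T\geq1$, the norms $\|Tw\|$, $\|T_0w\|$ and $\|w\|_G$ are comparable, and (\ref{nf0}) remains valid for $T$ and $S$. From (\ref{TA}) and $|\sigma|\leq CNL$ we also get
\begin{equation}\label{TA2}
\|[T,A]w\|\leq CNL\|Tw\| .
\end{equation}

The linearization of (\ref{NS}) contains one more term, which has the form (\ref{swap}). Let $Y=(x\times\nabla f)\cdot\nabla$, where $f$ is a real polynomial of degree less than $M$, and let $L'=[x\times\nabla f]$. For $w\in H$ we write
\[
A^{-1}w=\psi_1+\psi_2,\qquad\psi_1=A^{-1}P_{2M}w,\quad\psi_2=A^{-1}Q_{2M}w .
\]
The operator $T$ commutes with $Q_{2M}$. Hence, by (\ref{TA2}),
\[
4M^2\|T\psi_2\|\leq\|AT\psi_2\|\leq\|Tw\|+CNL\|T\psi_2\|,
\]
and so $\|T\psi_2\|\leq CN^{-2}\|Tw\|$. Proposition~\ref{calc}(iii) applies to $Y$ with $p=0$ and $\|b\|\leq CNL'$. It gives
\[
\|(T_0-1)Y\psi_2\|\leq CNL'\|T\psi_2\|\leq CL'\|Tw\| .
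\]
The function $Y\psi_1$ has degree less than $4M$, so $\|(T_0-1)Y\psi_1\|\leq Ce^{-cN}L'\|w\|$ by (\ref{crude}). Finally, $\|YA^{-1}w\|\leq L'\|w\|\leq L'\|Tw\|$. Altogether, $\|TYA^{-1}w\|\leq CL'\|Tw\|$.

It remains to examine the dependence on $a$. The formulas above define $T=T_a$ and $S=S_a$ for all $a\in P_MH$. The operator $S_a$ is linear in $a$, and the weight $G$ is affine in $a$. The derivative of $T_a$ in the direction $\dot a$ is
\[
T_a'(\dot a)=Q_{2M}\Op(\chi\dot G_0e^G)Q_{2M},\qquad|\dot G_0|\leq\|u[\dot a]\|_\infty\leq CN\|\dot a\|,
\]
where $\dot G_0$ is the function $G_0$ associated with $\dot a$. Thus $\|T'_a(\dot a)w\|\leq C\|u[\dot a]\|_\infty\|Q_{2M}w\|_G$. The second derivative has the same form, with two factors $\chi\dot G_0$. By (\ref{crude}), $T_a-1$ and both derivatives are $\mathcal{O}(N^CE^{1/2})$ from $H^{-2}$ to $H^2$ when $a\in\cK$.

The outcome of this section is the following normal form. The estimates extend from smooth functions to $H$ by continuity.

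\begin{prop}\label{nf}
For $a\in\cK$, the real operators $T_a$ and $S_a$ have the following properties.
\begin{enumerate}
\item[\rm(i)] $T_a$ is selfadjoint, $T_a\geq1$, $T_a-1=Q_{2M}(T_a-1)Q_{2M}$, and $\|(T_a-1)Q_{4N}\|\leq E^{-1}$. The norm of $T_a$ on $H^s$, $|s|\leq2$, is at most $E$. The operator $T_a-1$ and its first two derivatives in $a$ have norm at most $E$ from $H^{-2}$ to $H^2$.
\item[\rm(ii)] $S_a$ is skew-adjoint, commutes with $P_N$, and is linear in $a$. For all $a\in P_MH$ we have $\|(\Lambda+N)^{-1}S_a\|\leq C\|u[a]\|_\infty$.
\item[\rm(iii)] For $w\in H$ and $f,\dot a\in P_MH$,
\begin{align}
\|T_a(A+X_a)w-(A+S_a)T_aw\|&\leq C\eta N\,\|T_aw\|,\label{e1}\\
\|T_a(u[w]\cdot\nabla f)\|&\leq C\,[x\times\nabla f]\,\|T_aw\|,\label{e2}\\
\|T_a'(\dot a)w\|&\leq C\,\|u[\dot a]\|_\infty\|T_aw\| .\label{e3}
\end{align}
\end{enumerate}
\end{prop}

\Remark The large number $E$ does not occur in (iii). In what follows it will only multiply the tail $Q_M\omega$ and the tail of $g$, which are smaller than $E^{-3}$.

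\section{Normal form for the nonlinear equation}

When $a=P_M\omega$ belongs to $\cK$, we put
\[
v=\Theta(\omega)=T_a\omega .
\]
Then $P_Mv=a$ and $\omega=T_a^{-1}v$. The operator $T_a$ is invertible on $L^2$ and $T_a-1$ is smoothing, so $\Theta$ is a homeomorphism of $\{\omega\in H^{1/2};\ P_M\omega\in\cK\}$ onto itself. The set $\Theta(\cB)$ is open in $H^{1/2}$, and $\|Q_Mv\|\leq E^{-2}$ on it. As long as a solution of (\ref{NS}) stays in $\cB$, its image satisfies
\begin{equation}\label{veq}
\partial_tv+Av+S_aQ_Mv=F(v),
\end{equation}
where
\[
F(v)=Av+S_aQ_Mv+T_a\cV(\omega)+T'_a(P_M\cV(\omega))\,\omega .
\]
The second order terms in $F$ combine to $[A,T_a]\omega$, so $F$ takes its values in $H^{-1}$.

We shall estimate $F$ in the Hilbert norms
\[
|W|_+=\bigl(\|W\|^2+N\|P_MW\|^2\bigr)^{1/2},\qquad|f|_-=\|(\Lambda+N)^{-1}f\| .
\]
Notice that $|f|_-\leq\min(\|f\|/N,\|f\|_{-1})$. Let $\omega_j=a_j+z_j\in\cB$, $j=1,2$, where $a_j=P_M\omega_j$. We use the abbreviations
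\[
v_j=\Theta(\omega_j),\quad w=\omega_1-\omega_2,\quad W=v_1-v_2,\quad T=T_{a_1},\quad S=S_{a_1}.
\]
We write $f\equiv f'$ when $|f-f'|_-\leq C\eta|W|_+$. Any term of size $N^CE^{-1}\|W\|$ in $H^{-1}$ is $\equiv0$, because $N$ is large depending on $\eta$.

We have $a_1-a_2=P_MW$ and $W=Tw+(T_{a_1}-T_{a_2})z_2$. Since $\cK$ is convex, Proposition~\ref{nf}(i) gives
\begin{equation}\label{bilip}
\|W-Tw\|_2\leq E^{-2}\|W\|,\qquad\|w\|\leq\|Tw\|\leq2\|W\|\leq4E\|w\| .
\end{equation}
The difference $F(v_1)-F(v_2)$ is the sum of $AW$ and four terms, which we consider in turn.

\medskip\noindent 1. {\it The averaged transport term.} By Proposition~\ref{nf}(ii),
\begin{equation}\label{low}
|S_aP_MW|_-\leq CL\|P_MW\|\leq C\eta|W|_+,\qquad a\in\cK ,
\end{equation}
and $|S_{a_1-a_2}Q_Mv_2|_-\leq CNE^{-2}\|W\|$. Therefore $S_{a_1}Q_Mv_1-S_{a_2}Q_Mv_2\equiv SW$.

\medskip\noindent 2. {\it The variation of $\cV$.} We have
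\[
\cV(\omega_1)-\cV(\omega_2)=-(A+X_{a_1})w-u[w]\cdot\nabla(a_2+\ell)-u[z_1]\cdot\nabla w-u[w]\cdot\nabla z_2 .
\]
By (\ref{bil}), the last two terms have size $CE^{-3}\|w\|$ in $H^{-1}$, so they are $\equiv0$ after $T$ has been applied. The same is true of the second term, by (\ref{e2}) and (\ref{B}). From (\ref{e1}) and (\ref{bilip}) we get
\[
T(\cV(\omega_1)-\cV(\omega_2))\equiv-(A+S)Tw\equiv-(A+S)W .
\]

\medskip\noindent 3. {\it The variation of $T_a$.} By (\ref{bil}), the map $\cV$ has Lipschitz constant $CN$ from $L^2$ to $H^{-2}$ on the ball $\|\omega\|_{1/2}\leq CN$. Since $Q_{2M}\cV(a_2)=Q_{2M}g$, it follows that $\|Q_{2M}\cV(\omega_2)\|_{-2}\leq CNE^{-3}$. Hence
\[
(T_{a_1}-T_{a_2})\cV(\omega_2)=(T_{a_1}-T_{a_2})Q_{2M}\cV(\omega_2)\equiv0 .
\]

\medskip\noindent 4. {\it The time derivative of the weight.} Let $\dot a_j=P_M\cV(\omega_j)$. Then $\|\dot a_j\|\leq CN^2$ by (\ref{B}), and $\|\dot a_1-\dot a_2\|\leq CN^3\|w\|$. We have
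\[
T'_{a_1}(\dot a_1)\omega_1-T'_{a_2}(\dot a_2)\omega_2=T'_{a_1}(\dot a_1)w+\bigl(T'_{a_1}(\dot a_1)-T'_{a_2}(\dot a_2)\bigr)z_2 .
\]
The first term on the right is $\equiv0$ by (\ref{e3}) and (\ref{B}). The second has norm at most $CN^3E^{-2}\|W\|$, so it is $\equiv0$ too.

\medskip
Adding up, we find
\begin{equation}\label{lip}
|F(v_1)-F(v_2)|_-\leq C\eta\,|v_1-v_2|_+,\qquad v_1,v_2\in\Theta(\cB).
\end{equation}

We next extend (\ref{veq}) to all of $H$. By the Kirszbraun--Valentine theorem~\cite{Va}, a Lipschitz map from a subset of a real Hilbert space to a real Hilbert space extends to the whole space with the same constant. We extend $F$ in this way and compose it with the nearest point projection onto a $|\cdot|_-$-ball containing $F(\Theta(\cB))$. The resulting map $\widetilde F:H\to H^{-1}$ is bounded, agrees with $F$ on $\Theta(\cB)$, and satisfies (\ref{lip}) everywhere.

The term $S_aQ_Mv$ is not small, and it has to be cut off by hand. Let $\pi$ be the nearest point projection of $P_MH$ onto $\cK$. Let $\beta(t)$ be equal to $1$ for $t\leq E^{-2}$, equal to $0$ for $t\geq E^{-1}$, and affine in $\log t$ in between. Then
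\[
|\beta(t)-\beta(t')|\,t'\leq(t-t')/\sqrt N,\qquad0\leq t'\leq t .
\]
Put $\Sigma(v)=\beta(\|Q_Mv\|)\,S_{\pi(P_Mv)}Q_Mv$. This is bounded in $H^{-1}$ and equals $S_aQ_Mv$ on $\Theta(\cB)$. Let $v_1,v_2\in H$ be labelled so that $\|Q_Mv_2\|\leq\|Q_Mv_1\|$, and write $\beta_j$, $\pi_j$ for the corresponding values of $\beta$, $\pi$. With $W=v_1-v_2$,
\[
\Sigma(v_1)-\Sigma(v_2)=\beta_1S_{\pi_1}Q_MW+(\beta_1-\beta_2)S_{\pi_1}Q_Mv_2+\beta_2S_{\pi_1-\pi_2}Q_Mv_2 .
\]
In the norm $|\cdot|_-$, the second term is at most $CLN^{-1/2}\|W\|=C\eta\|W\|$, and the third is at most $CNE^{-1}\|W\|$. By (\ref{low}), the first term is $\equiv\beta_1S_{\pi_1}W$.

Setting $\cN=\widetilde F-\Sigma$, we arrive at the following statement.

\begin{prop}\label{prep}
There is a bounded, globally Lipschitz map $\cN:H\to H^{-1}$ such that $\Theta$ takes every solution of {\rm(\ref{NS})} which stays in $\cB$ to a solution of
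\begin{equation}\label{peq}
\partial_tv+Av=\cN(v).
\end{equation}
For any $v_1,v_2\in H$ there is a skew-adjoint operator $S$, bounded from $H^1$ to $H$ and commuting with $P_N$, such that
\[
|\cN(v_1)-\cN(v_2)+S(v_1-v_2)|_-\leq C\eta\,|v_1-v_2|_+ .
\]
\end{prop}

\section{Invariant cones and the inertial manifold}

We now use the method of invariant cones~\cite{MS},~\cite{Ze}. The argument is standard, and we include it because of the skew-adjoint term. In this section $P=P_N$ and $Q=Q_N$, and $C_*$ denotes positive constants that may depend on $N$ and on the equation.

The norm of $e^{-tA}$ from $H^{-1}$ to $H^{1/2}$ is $\mathcal{O}(t^{-3/4})$. By Duhamel's formula, (\ref{peq}) is therefore globally well posed in $H$. The solutions satisfy
\begin{equation}\label{duh}
\begin{aligned}
\|Qv(t)\|&\leq e^{-N^2t}\|Qv(0)\|+C_*, && t\geq0,\\
\|v_1(t)-v_2(t)\|_{1/2}&\leq C_*\|v_1(0)-v_2(0)\|, && 1\leq t\leq2 .
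\end{aligned}
\end{equation}
They lie in $L^2_{\rm loc}(H^1)$, with time derivatives in $L^2_{\rm loc}(H^{-1})$, which justifies the next computation.

Let $W$ be the difference of two solutions, and put $\Xi=\|QW\|^2-\|PW\|^2$. The operator $D=|A-N^2|$ satisfies
\[
D\geq N,\qquad D\geq\tfrac12N^2P_M,\qquad(\Lambda+N)^2\leq10ND .
\]
For the last inequality we use $D\geq\frac12|\Lambda^2-N^2|$ and $\Lambda+N\leq5N|\Lambda-N|$. It follows that $|W|_+\|(\Lambda+N)W\|\leq C(DW,W)$. We take the scalar product of the equation for $W$ with $(Q-P)W$. The operator $S$ of Proposition~\ref{prep} drops out, since $(Q-P)S$ is skew-adjoint. Thus
\[
\tfrac12\partial_t\Xi+N^2\Xi\leq-(DW,W)+C\eta\,|W|_+\|(\Lambda+N)W\|\leq-(1-C\eta)(DW,W).
\]
We fix $\eta$ so that $C\eta\leq1/2$, and this also fixes $C_0$. Put $\theta_\pm=N^2\pm N/4$. Since $|\Xi|\leq\|W\|^2$, we obtain, for $s\leq t$ and $\theta=\theta_\pm$,
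\begin{equation}\label{cone}
e^{2\theta t}\,\Xi(t)+\frac N2\int_s^te^{2\theta\tau}\|W(\tau)\|^2\,d\tau\leq e^{2\theta s}\,\Xi(s).
\end{equation}

Let $\widetilde\cM$ be the set of values $v(0)$ of those solutions of (\ref{peq}) which are defined on $\R$ and for which $Qv$ is bounded. This set is invariant, and $\|Qv\|\leq C_*$ on it, by (\ref{duh}). For two such solutions we let $s\to-\infty$ in (\ref{cone}) and get $\Xi\leq0$. Hence $\widetilde\cM$ is the graph of a map with Lipschitz constant $1$, defined on a subset of $PH$.

This subset is all of $PH$. To see this, let $p\in PH$ and let $n$ be a positive integer. Consider the solutions with $v(-n)=p'\in PH$. The map $p'\mapsto Pv(0)$ is the sum of the invertible linear map $e^{-nA}$ and a bounded continuous map. By Brouwer's theorem it takes the value $p$. Let $v_n$ be a corresponding solution. Then $\|Qv_n\|\leq C_*$. Moreover, $Pv_n$ is bounded on each fixed interval $[-j,0]$, uniformly in $n$, because $P\cN$ is bounded. By (\ref{duh}), the sequence $v_n(-j)$, $n>j$, is bounded in $H^{1/2}$, and so it is relatively compact in $H$. A diagonal subsequence converges to a solution on $\R$ with $Qv$ bounded and $Pv(0)=p$.

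The flow on $\widetilde\cM$ is thus given by an ordinary differential equation in $PH$ with a Lipschitz right hand side. Solving it backwards for unit time and using (\ref{duh}), we see that the distances of $H$ and $H^{1/2}$ are equivalent on $\widetilde\cM$. For two solutions on $\widetilde\cM$, the same equation gives $\|W(\tau)\|\geq\|W(0)\|/C_*$ for $0\leq\tau\leq1$. We have $\Xi(0)\leq0$ and $-\Xi(t)\leq\|W(t)\|^2$, so (\ref{cone}) with $\theta=\theta_-$ yields
\begin{equation}\label{slow}
\|W(t)\|\geq C_*^{-1}e^{-\theta_-t}\|W(0)\|,\qquad t\geq0 .
\end{equation}

Let now $v$ be any solution of (\ref{peq}) on $[0,\infty)$. Let $\bar v_n$ be the solution on $\widetilde\cM$ with $P\bar v_n(n)=Pv(n)$, and put $W_n=v-\bar v_n$. Then $\Xi(n)\geq0$, and (\ref{cone}) gives
\[
\|PW_n(0)\|^2+\frac N2\int_0^ne^{2\theta_+\tau}\|W_n(\tau)\|^2\,d\tau\leq\|QW_n(0)\|^2\leq(\|v(0)\|+C_*)^2 .
\]
Hence a subsequence of $\bar v_n(0)$ converges in $\widetilde\cM$. For the limiting solution $\bar v$, the integral over $[0,\infty)$ obeys the same bound. By (\ref{duh}),
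\begin{equation}\label{track}
\|v(t)-\bar v(t)\|_{1/2}\leq C_*(1+\|v(0)\|)\,e^{-\theta_+t},\qquad t\geq2 .
\end{equation}

We return to the original equation. First, a solution $v$ of (\ref{peq}) which stays in $\Theta(\cB)$ on a time interval is the image of a solution of (\ref{NS}) there. Indeed, let $\omega$ solve (\ref{NS}) with the corresponding initial value. By uniqueness, $\Theta(\omega)=v$ up to and including the first time at which $\omega$ reaches the boundary of $\cB$. Since $\Theta$ is injective on $\overline\cB$, there is no such time in the interval.

Define
\[
\cM=\{\omega(0);\ \omega\text{ solves (\ref{NS})},\ \omega(t)\in\cB\text{ for all }t\geq0,\ \Theta(\omega(0))\in\widetilde\cM\}.
\]
This set is positively invariant under (\ref{NS}). It contains the attractor, because the attractor consists of complete trajectories in $\cC$.

The set $\Theta(\cM)$ is open in $\widetilde\cM$. Indeed, by Proposition~\ref{absorb} there is a $t_0$ such that all solutions of (\ref{NS}) starting in $\cB$ lie in $\cC$ for $t\geq t_0$. A solution on $\widetilde\cM$ which starts close enough to a given point of $\Theta(\cM)$ stays in $\Theta(\cB)$ on $[0,t_0]$. It therefore comes from a solution of (\ref{NS}), and that solution never leaves $\cB$. By (\ref{bilip}), the map $P\Theta$ is a bi-Lipschitz bijection of $\cM$ onto a bounded open subset of $PH$. The dimension of $PH$ is $N^2-1$.

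Let $\omega$ be an arbitrary solution of (\ref{NS}). Once it has entered $\cC$, we apply (\ref{track}) to $v=\Theta(\omega)$. The set $\Theta(\cC)$ is compact in the open set $\Theta(\cB)$. So $\bar v$ stays in $\Theta(\cB)$ after a further time which does not depend on $\omega$. From then on, $\Theta^{-1}(\bar v)$ is a solution of (\ref{NS}) on $\cM$. The estimates (\ref{slow}) and (\ref{track}) carry over to the original variables by (\ref{bilip}).

Finally, take two points of $\cM$ and use the notation of section 5. Then $\|W\|\leq2\|PW\|$, and
\[
PW=PTP_{4N}w+P(T-1)Q_{4N}w+P(W-Tw).
\]
The last two terms together have norm at most $3E^{-1}\|W\|$. Hence $\|w\|\leq2\|W\|\leq8E\|P_{4N}w\|$.

Restoring the viscosity, we obtain the main result of the paper.

\begin{theo}\label{main}
There is an absolute constant $C_0$ with the following property. Let $\nu>0$, let $g$ and $\kappa$ satisfy {\rm(\ref{Gr})}, and let $N\geq C_0\Gamma^2\log^2\Gamma$ be an integer. Then there is a set $\cM\subset H$ such that:
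\begin{enumerate}
\item[\rm(a)] $\cM$ is positively invariant under {\rm(\ref{NS})} and contains the global attractor. It is the bi-Lipschitz image of an open subset of $\R^{N^2-1}$. In this chart, the flow is given by an ordinary differential equation with a Lipschitz right hand side.
\item[\rm(b)] For every solution $\omega$ of {\rm(\ref{NS})} there are $t_1$, $C_1$ and a solution $\bar\omega(t)\in\cM$, $t\geq t_1$, such that
\[
\|\omega(t)-\bar\omega(t)\|\leq C_1e^{-\nu(N^2+N/4)t},\qquad t\geq t_1 .
\]
The numbers $t_1$ and $C_1$ are uniform for $\omega(0)$ in a bounded subset of $H$.
\item[\rm(c)] There is a $C_2$ such that any two solutions on $\cM$ satisfy
\[
\|\omega_1(t)-\omega_2(t)\|\geq C_2^{-1}e^{-\nu(N^2-N/4)t}\|\omega_1(0)-\omega_2(0)\|,\qquad t\geq0 .
\]
\item[\rm(d)] On $\cM$, the vorticity is a Lipschitz function of its spherical harmonics of degree less than $4N$.
\end{enumerate}
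In particular, {\rm(\ref{NS})} has an inertial manifold of dimension at most $C\,\Gamma^4\log^4\Gamma$.
\end{theo}

\Remark The theorem concerns the equation (\ref{NS}) itself, without a cutoff. The power bound is for the dimension only. The Lipschitz constants and the constants $C_1$, $C_2$ are not claimed to be polynomial in $\Gamma$. Analyticity of the force was used to make the tail $Q_M\omega$ exponentially small, and we prove no power bound for forces of finite smoothness.

\section{Zonal flows: the case of overlapping clusters}

We take $\nu=1$ and $\kappa=0$. For $U\geq0$, the function $\omega_*=U(3x_3^2-1)$ is a steady solution of (\ref{NS}) with $g=6\omega_*$. Its velocity is $Ux_3\partial_\varphi$, where $\varphi$ is the longitude. The condition (\ref{Gr}) holds when $\Gamma\geq\max(2,12U)$. By (\ref{swap}), the linearized equation is $\partial_tw+\cL_Uw=0$, with
\[
\cL_U=A+Ux_3\partial_\varphi(1-6A^{-1}).
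\]
On functions proportional to $e^{im\varphi}$ this is, apart from the last factor, the operator $-\Delta+imUx_3$ studied in section 6 of~\cite{HS}. The second averaged correction computed there has maximum $1/4$. This suggests that the top of each cluster of eigenvalues moves to the right by $U^2/4$. We shall prove directly what we need when $U^2$ is comparable to the gap.

Let $m=N-1$ and $U=2\gamma\sqrt{2m}$, where $0\leq\gamma\leq\sqrt2$. Then $12U\leq48\sqrt N$. We use the orthonormal basis $Y^m_{m+j}$, $j\geq0$, of the functions proportional to $e^{im\varphi}$. Multiplication by $x_3$ connects only the indices $j-1$ and $j$, with the coefficient
\[
c_j=\Bigl(\frac{j(2m+j)}{4(m+j)^2-1}\Bigr)^{1/2}.
\]
Notice that $2mc_j^2\leq j$, and that $2mc_j^2\to j$ as $m\to\infty$. On this subspace,
\[
\frac{\cL_U-m(m+1)}{2m}=D_m+V_m,\qquad V_m=i\gamma\sqrt{2m}\,x_3(1-6A^{-1}),
\]
where $D_m$ is diagonal with the entries $j(2m+j+1)/(2m)\geq j$.

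The entries of $D_m+V_m$ converge to those of the operator
\[
\cL_\infty=z\partial_z+i\gamma(z+\partial_z)=(z+i\gamma)(\partial_z+i\gamma)+\gamma^2
\]
in the orthonormal basis $z^j/\sqrt{j!}$ of the Fock space of entire functions. This operator has compact resolvent. The solutions of $\cL_\infty f=\rho f$ are the multiples of $e^{-i\gamma z}(z+i\gamma)^{\rho-\gamma^2}$, so the eigenvalues are $\gamma^2+j$, $j\geq0$. The spectral projection for the disc $|\rho-\gamma^2|<1/2$ depends continuously on $\gamma$. It therefore has rank one, as it does for $\gamma=0$.

Now write
\[
(D_m+V_m-\rho)(D_m+1)^{-1}=1+(V_m-1-\rho)(D_m+1)^{-1}.
\]
The last term is a tridiagonal matrix. Its entries converge as $m\to\infty$, and those in row $j$ are $\mathcal{O}((1+j)^{-1/2})$ uniformly in $m$. So it converges in norm, uniformly for bounded $\gamma$ and $\rho$. The same is true of $(D_m+1)^{-1}$. Hence the resolvents of $D_m+V_m$ converge to that of $\cL_\infty$, uniformly on the circles $|\rho-\gamma^2|=1/2$.

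It follows that there is an absolute constant $N_1\geq4$ such that, for $N\geq N_1$, the operator $\cL_U$ has an eigenvalue $\lambda(\gamma)$ which is continuous in $\gamma$ and satisfies $|\lambda(\gamma)-m(m+1)-2m\gamma^2|<m$. In particular,
\begin{equation}\label{branch}
\lambda(0)=N(N-1),\qquad\Re\lambda(\sqrt2)>N^2+2N-3>N(N+1).
\end{equation}
We draw two conclusions from (\ref{branch}).

First, choose $\gamma$ so that $\Re\lambda(\gamma)=N^2$, and let $f$ be the corresponding eigenfunction. Since $m\neq0$, the norm of $w_0=\Re(e^{-\lambda t}f)$ is a positive multiple of $e^{-N^2t}$. Choose $\theta\in(N^2,2N^2)$ which is not the real part of an eigenvalue of $\cL_U$. The operator $\cL_U$ is sectorial with compact resolvent, so $\cL_U-\theta$ has an exponential dichotomy. The quadratic map $w\mapsto u[w]\cdot\nabla w$ is bounded from $H^1$ to $L^2$. For large $t_0$, the equation
\[
\partial_tw_1+\cL_Uw_1=-u[w_0+w_1]\cdot\nabla(w_0+w_1)
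\]
can therefore be solved on $[t_0,\infty)$ by contraction in the norm $\sup e^{\theta t}\|w_1(t)\|_1$. Then $\omega=\omega_*+w_0+w_1$ solves (\ref{NS}), and $\|\omega(t)-\omega_*\|$ is comparable to $e^{-N^2t}$ for large $t$.

This is incompatible with (a), (b), (c) of Theorem~\ref{main}. Indeed, by (a) we would have $\omega_*\in\cM$. Let $\bar\omega$ be given by (b). If $\bar\omega=\omega_*$, then $\omega$ approaches $\omega_*$ at a rate of at least $N^2+N/4$. Otherwise, by (c), it does so at a rate of at most $N^2-N/4$.

Second, the failure cannot be repaired by choosing other rates. Let $\mu_1(U)\leq\mu_2(U)\leq\cdots$ be the real parts of the eigenvalues of $\cL_U$ on the complexification of $H$, repeated according to algebraic multiplicity. They are continuous in $U$, since the family $\cL_U$ is analytic and locally uniformly sectorial, with compact resolvent. Suppose that $\mu_{N^2-1}(U)<\mu_{N^2}(U)$ for all $\gamma\in[0,\sqrt2]$, and let $\theta(\gamma)$ be the midpoint of this gap. Then $\theta(0)=N^2$, and $\theta(\gamma)$ is never the real part of an eigenvalue. The zonal harmonic of degree $N$ is an eigenfunction with eigenvalue $N(N+1)$ for every $U$. By continuity, $\Re\lambda(\gamma)<\theta(\gamma)<N(N+1)$ for all $\gamma$, which contradicts (\ref{branch}). So the gap closes for some $\gamma$. If $d+1$ is not a square, then $\mu_d=\mu_{d+1}$ already for $U=0$.

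We have established the following counterpart of Theorem~\ref{main}.

\begin{theo}\label{sharp}
There is an absolute constant $N_1$ such that the following holds, with $\nu=1$ and $\kappa=0$.
\begin{enumerate}
\item[\rm(i)] For every integer $N$ with $N_1\leq N\leq(\Gamma/48)^2$, there is a force $g=6U(3x_3^2-1)$ satisfying {\rm(\ref{Gr})} for which no set has the properties {\rm(a), (b), (c)} of Theorem~{\rm\ref{main}}.
\item[\rm(ii)] For every integer $d$ with $N_1^2\leq d+1\leq(\Gamma/48)^4$, there is a force of the same form, satisfying {\rm(\ref{Gr})}, for which the linearization at $\omega_*$ has $\mu_d=\mu_{d+1}$. In particular, for this force there is no normally hyperbolic inertial manifold of dimension $d$.
\end{enumerate}
\end{theo}

\Remark Thus the exponent $4$ is optimal when a single large dimension, with separated rates, is required to serve all forces satisfying (\ref{Gr}). Theorem~\ref{sharp} does not rule out inertial manifolds of smaller dimension for an individual force. We do not know whether the logarithm in (\ref{N}) can be removed.

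\end{document}
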